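\documentclass[11pt, a4paper]{article}

\usepackage[UKenglish]{babel}
\usepackage{a4wide}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage{hyperref}
\hypersetup{colorlinks, urlcolor=blue, citecolor=blue, linkcolor=blue}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\calB{\mathcal{B}}
\def\calE{\mathcal{E}}
\def\epsilon{\varepsilon}
\def\emm{\mathrm{e}}
\def\conn{\leftrightarrow}

\title{Polymers without expansion: the low-temperature Potts model\\ on every graph with long-range order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Polymer methods give efficient algorithms for the ferromagnetic Potts model at low temperatures on expanders, on lattices and on sparse random graphs. In each case the geometry of the graph is used to count the deviations from a ground state. Some assumption is needed for these methods, since on general graphs the problem is \#BIS-hard at arbitrarily low temperatures.

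We show that it suffices for the model to have an ordered phase. Suppose that bond percolation with edge probability $1-\emm^{-b}$ connects every pair of vertices with probability at least $1/2$. With no assumption on degrees, expansion or volume growth, we obtain a deterministic FPTAS and a polynomial-time sampler for all inverse temperatures $\beta\geq \frac1s\log q+O(b)$, where $s\geq 1$ is the strength of the graph. For $\beta\geq \log q+O(b)$, the random-cluster dynamics mixes in $O(bm\log m)$ steps, where $m$ is the number of edges. In particular, we obtain algorithms on every vertex-transitive graph of degree $\Delta$ for $\beta\geq\frac2\Delta\log q+O_\Delta(1)$, and on every $\alpha$-expander of arbitrary degrees, with $\alpha\le1$, for $\beta\geq\log q+O(\log\frac2\alpha)$. Our polymers are the blocks of a quotient graph. They are counted by a percolation argument, and their compatibility relation is not pairwise.
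\end{abstract}

\section{Introduction}

Polymer models describe a low-temperature spin system as a dilute gas of deviations from a ground state. Since the work of Helmuth, Perkins and Regts~\cite{HPR} and Jenssen, Keevash and Perkins~\cite{JKP}, they have been the main source of counting and sampling algorithms in this regime. The algorithms need the weight of a polymer to decay faster than the number of polymers grows, and this has been verified separately for each class of graphs. In this paper we derive it from a single physical hypothesis, namely that the model is ordered at some fixed temperature.

We work with the $q$-state ferromagnetic Potts model. Throughout, $G=(V,E)$ is a finite connected graph with $n$ vertices and $m$ edges, and loops and parallel edges are allowed. At inverse temperature $\beta>0$, a colouring $\sigma\colon V\to[q]$ has weight $\emm^{\beta m_G(\sigma)}$, where $m_G(\sigma)$ counts monochromatic edges. We write $Z_{G,q,\beta}$ for the total weight and $\mu_{G,q,\beta}$ for the Gibbs distribution. We use the random-cluster representation~\cite{Grimmett}, written in terms of the set $D$ of \emph{closed} edges. Let $\nu(D)+1$ be the number of components of $(V,E\setminus D)$ and let $y=1/(\emm^\beta-1)$. Then
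\begin{equation}\label{eq:rc}
Z_{G,q,\beta}=q\,y^{-m}\,\Xi_G(y),\qquad\text{where}\qquad \Xi_G(y)=\sum_{D\subseteq E}y^{|D|}q^{\nu(D)}.
\end{equation}
The random-cluster distribution is $\pi_{G,q,\beta}(D)=y^{|D|}q^{\nu(D)}/\Xi_G(y)$. It is defined for every real $q\geq1$, and for such $q$ we take~\eqref{eq:rc} as the definition of $Z_{G,q,\beta}$. For integer $q$, giving each component an independent uniform colour turns a sample from $\pi_{G,q,\beta}$ into a sample from $\mu_{G,q,\beta}$.

For $q\geq3$, approximating $Z_{G,q,\beta}$ is \#BIS-hard~\cite{GJ}. This holds on graphs of maximum degree $\Delta\geq 3$ as soon as $\beta$ exceeds
\[
\beta_c(q,\Delta)=\log\frac{q-2}{(q-1)^{1-2/\Delta}-1},
\]
the critical point of the random $\Delta$-regular graph~\cite{GSVY}. Liu and Yin~\cite{LY} recently gave a subexponential algorithm for all graphs. Polynomial-time algorithms at low temperature are known for lattices~\cite{HPR,BCHPT}, bounded-degree expanders~\cite{JKP,CGGPSV,HJP,CDFKPY} and random graphs~\cite{GGSm,GS}. Galanis, Goldberg and Stewart~\cite{GGS} removed the bound on the degrees for graphs in which the boundary of a set is proportional to its total degree. Narang~\cite{Narang} extended this to graphs with at most $k$ small Laplacian eigenvalues, in time $\emm^{O(k)}\mathrm{poly}(n)$.

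Blanca and Gheissari~\cite{BG} asked which structural properties of a graph make low-temperature sampling tractable, and they proposed that the key property is supercriticality of bond percolation. They proved fast mixing of the random-cluster dynamics under three hypotheses: the degrees are bounded; percolation has a giant component whose complement has only small components; and the graph is either locally treelike or of at most stretched-exponential volume growth. They also showed that mixing can be exponentially slow at arbitrarily low temperatures without a percolation hypothesis. We show that a percolation hypothesis is enough on its own.

\subsection{Main Results}

For $b>0$, let $\P_b$ denote bond percolation in which each edge is closed with probability $\emm^{-b}$, independently. We write $u\conn v$ if $u$ and $v$ are joined by an open path.

\begin{definition}\label{def:params}
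The \emph{connection threshold} $b(G)$ is the least real $b\geq1$ such that $\P_b(u\conn v)\geq 1/2$ for all $u,v\in V$. The \emph{strength} $s(G)$ is the largest $s$ such that $\nu(D)\leq|D|/s$ for all $D\subseteq E$.
\end{definition}

A class of graphs has bounded connection threshold if and only if the Potts model has long-range order on it, uniformly, at some fixed temperature (Lemma~\ref{lem:lro}). We always have $s(G)\geq1$. If $G$ is $\lambda$-edge-connected then $s(G)\geq\lambda/2$, because $\lambda$ edges of $D$ leave each of the $\nu(D)+1$ components whenever $\nu(D)>0$.

Our first result gives approximate counting and sampling algorithms.\footnote{An $\epsilon$-approximation to $Z$ is a number in $[\emm^{-\epsilon}Z,\emm^\epsilon Z]$. An $\epsilon$-sample from $\pi$ is a random variable whose law is within total variation distance $\epsilon$ of $\pi$. We take $0<\epsilon\le 1/2$, we count arithmetic operations on reals at unit cost, and the algorithms are given the bound $b$. Logarithms are natural.}

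\begin{theorem}\label{thm:main}
Let $b\geq1$. For every graph $G$ with $b(G)\leq b$, every real $q\geq1$ and every
\[
\beta\geq\frac{\log q}{s(G)}+4b+70,
\]
an $\epsilon$-approximation to $Z_{G,q,\beta}$ can be computed deterministically, and an $\epsilon$-sample from $\pi_{G,q,\beta}$ can be generated, in time $(bm/\epsilon)^{O(b)}$.
\end{theorem}

The \emph{random-cluster dynamics} repeatedly picks a uniformly random edge and resamples its state from $\pi_{G,q,\beta}$, conditioned on all other edges. At slightly lower temperatures, it gives a near-linear sampler.

\begin{theorem}\label{thm:glauber}
For every graph $G$ with $b(G)\leq b$, every real $q\geq1$ and every $\beta\geq\log q+4b+70$, the random-cluster dynamics is within total variation distance $\epsilon$ of $\pi_{G,q,\beta}$ after $O(bm\log(m/\epsilon))$ steps, from any initial state. The implied constant is absolute.
\end{theorem}

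Each step takes amortised time $O(\log^2m)$ with a dynamic connectivity structure~\cite{HLT}. The two theorems apply to the following classes (see Section~\ref{sec:apps}).
\begin{itemize}
\item \emph{Vertex-transitive graphs.} There are an FPTAS and a polynomial-time sampler on all vertex-transitive graphs of degree $\Delta$ when $\beta\geq\frac2\Delta\log q+O_\Delta(1)$.
\item \emph{Expanders of arbitrary degrees.} For edge expansion $\alpha\leq1$, both theorems apply when $\beta\geq\log q+4\log\frac1\alpha+77$. The threshold in~\cite{JKP} is $(4+2\log(q\Delta))/\alpha$.
\item \emph{Random graphs with a given degree sequence.} For the model of~\cite{GGS}, the threshold improves from $Cd\log d\log q$ to $\log q+O(\log d)$.
\item \emph{Graphs of bounded resistance diameter}, again with no bound on the degrees.
\end{itemize}

\begin{remark}
The dependence on $q$ in both theorems is the natural one. Random $\Delta$-regular graphs have $b=O(1)$ and $s\geq\Delta/2$, and $\beta_c(q,\Delta)=\frac2\Delta\log q+o(1)$ as $q\to\infty$. On these graphs, Theorem~\ref{thm:main} therefore reaches the phase transition up to an additive constant. On the same graphs the random-cluster dynamics is exponentially slow for $\beta$ just below $\log(1+q/(\Delta-2))$~\cite{Coja}, so the coefficient of $\log q$ in Theorem~\ref{thm:glauber} cannot be reduced.

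The additive term is a real limitation. We do not reach the critical point itself, and our threshold does not tend to zero on very strong expanders, where~\cite{JKP,CDFKPY} cover temperatures that we do not. The giant component of a sparse Erd\H{o}s--R\'enyi graph has unbounded $b(G)$ and is not covered.
\end{remark}

\section{Polymers}\label{sec:polymers}

In earlier work a polymer is a connected set of deviating vertices or edges. This does not suit general graphs, where a few closed edges that lie far apart can cut off a large part of the graph. We instead group closed edges according to the cuts that they form.

For $D\subseteq E$, let $G_D$ be the graph obtained from $G$ by contracting every edge outside $D$. It is connected, its edge set is $D$, and its vertices are the components of $(V,E\setminus D)$. Recall that two non-loop edges are in the same \emph{block} of a graph if they are equal or lie on a common cycle. Two parallel edges count as a cycle.

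\begin{definition}\label{def:polymer}
The \emph{pieces} of $D$ are the blocks and the individual loops of $G_D$, viewed as sets of edges. They partition $D$. A \emph{polymer} is a non-empty set $F\subseteq E$ that has just one piece. Its weight is $w(F)=y^{|F|}q^{\nu(F)}$.
\end{definition}

Every single edge is a polymer, and so is every minimal edge cut. The next lemma is the usual block decomposition.

\begin{lemma}\label{lem:pieces}
Let $W\subseteq E$ have pieces $F_1,\dots,F_r$. Then each $F_i$ is a polymer. For every $D\subseteq W$ we have $\nu(D)=\sum_i\nu(D\cap F_i)$, and the pieces of $D$ are the pieces of the sets $D\cap F_i$.
\end{lemma}
\begin{proof}
The graph $G_W$ consists of its blocks and loops, glued at single vertices in a tree-like way. Contracting all edges of $G_W$ outside $F_i$ therefore leaves exactly the block or loop $F_i$. The resulting graph is $G_{F_i}$, so $F_i$ is a polymer. Next, $\nu(D)+1$ is the number of components of $G_W-D$, and $G_D$ is obtained from $G_W$ by contracting $W\setminus D$. Both operations can be carried out in each $G_{F_i}$ separately before gluing, which gives the remaining claims.
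\end{proof}

Thus $\pi_{G,q,\beta}(D)$ is proportional to the product of the weights of the pieces of $D$. Call a family of disjoint polymers \emph{compatible} if its members are the pieces of their union.

\begin{example}
In $K_4$, consider the three edges at a vertex. Any two of them are compatible polymers, since each is a loop in the quotient. The three together form a cut, and hence a single piece.
\end{example}

Compatibility is therefore not a pairwise relation, and neither the Koteck\'y--Preiss criterion nor the analysis of~\cite{CGGPSV,GGS} applies. What we gain is that these polymers can be counted on any graph. From now on we set
\[
z=2^{-28}\emm^{-b}.
\]

\begin{lemma}\label{lem:count}
If $b(G)\leq b$ then $\sum_{F\ni e}z^{|F|}\leq1$ for every edge $e$, where the sum is over polymers.
\end{lemma}

The idea of the proof is due to Easo, Severo and Tassion~\cite{EST}, who showed that percolation on an infinite graph implies an exponential bound on the number of minimal cutsets. We extend their argument from cutsets to blocks. Its key step is the following lemma, which is essentially theirs. We use Harris's inequality, which says that increasing events are positively correlated under $\P_b$. We also use the fact that the union of the open edges of $j$ independent samples from $\P_b$ is a sample from $\P_{jb}$.

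\begin{lemma}\label{lem:net}
Let $H$ be a finite connected graph, let $b\geq1$, and let $\calB$ be a family of vertex sets with no $k+1$ pairwise disjoint members. Suppose that, under $\P_b$, the open cluster of each vertex belongs to $\calB$ with probability at least $1/2$. Then there are vertices $v_1,\dots,v_t$ with $t\leq4k$ such that
\[
\P_b(v_i\conn\{v_1,\dots,v_{i-1}\})\geq\tfrac18\quad(2\le i\le t),\qquad
\P_b(v\conn\{v_1,\dots,v_t\})\geq\tfrac14\quad\text{for all }v.
\]
Moreover, $b(H)\leq b\lceil8\log(8k+2)\rceil$.
\end{lemma}
\begin{proof}
Choose $v_1$ arbitrarily. Given $v_1,\dots,v_i$, let $h(v)=\P_b(v\conn\{v_1,\dots,v_i\})$, and stop if $h\geq1/4$ everywhere. Otherwise, since $H$ is connected and $h(v_1)=1$, there is an edge $uv$ with $h(u)\geq1/4>h(v)$. Set $v_{i+1}=v$. Harris's inequality gives $h(v)\geq(1-\emm^{-b})h(u)\geq1/8$.

Let $A_i$ be the event that the cluster of $v_i$ is in $\calB$ and contains none of $v_1,\dots,v_{i-1}$. Then $\P_b(A_i)\geq\frac12-\frac14$. The events that occur give distinct clusters in $\calB$, so at most $k$ of them occur. Hence $t/4\leq k$.

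Finally, let $j=\lceil8\log(8k+2)\rceil$. Under $\P_{jb}$, each displayed connection fails with probability at most $(7/8)^j\leq1/(8k+2)$. Any two vertices are joined once $t+1\leq4k+1$ of these connections hold.
\end{proof}

Lemma~\ref{lem:count} is the only place where the hypothesis on $b(G)$ is used. In Section~\ref{sec:details} we prove it and deduce the following two lemmas, which together give Theorem~\ref{thm:main}.

\begin{lemma}\label{lem:sampler}
Under the hypotheses of Theorem~\ref{thm:main}, an $\epsilon$-sample from $\pi_{G,q,\beta}$ can be generated in time $(bm/\epsilon)^{O(b)}$.
\end{lemma}

\begin{lemma}\label{lem:counter}
Let $b(G)\leq b$ and $q\geq1$. Then $\Xi_G(y)\neq0$ for all complex $y$ with $|y|\leq\frac18z^2q^{-1/s(G)}$. Under the hypotheses of Theorem~\ref{thm:main}, an $\epsilon$-approximation to $Z_{G,q,\beta}$ can be computed deterministically in time $(m/\epsilon)^{O(b)}$.
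\end{lemma}

Theorem~\ref{thm:glauber} is proved in Section~\ref{sec:glauber}.

\section{Application to graph classes}\label{sec:apps}

We first justify the claim that bounded $b(G)$ is equivalent to long-range order.

\begin{lemma}\label{lem:lro}
Let $q\geq2$ be an integer and let $\theta>0$. If $\mu_{G,q,\beta}(\sigma_u=\sigma_v)\geq\frac1q+\theta$ for all $u,v$, then $b(G)\leq\max\{1,\beta\lceil1/\theta\rceil\}$. Conversely, if $\beta\geq b(G)+\log q$, then $\mu_{G,q,\beta}(\sigma_u=\sigma_v)\geq\frac1q+\frac14$ for all $u,v$.
\end{lemma}
\begin{proof}
We have $\mu_{G,q,\beta}(\sigma_u=\sigma_v)=\frac1q+(1-\frac1q)\pi_{G,q,\beta}(u\conn v)$. Under $\pi_{G,q,\beta}$, conditioned on all other edges, an edge is closed with probability between $\emm^{-\beta}$ and $q\emm^{-\beta}$. The first hypothesis therefore gives $\P_\beta(u\conn v)\geq\theta$, and the union of $\lceil1/\theta\rceil$ samples joins $u$ to $v$ with probability at least $1-1/\emm$. The second hypothesis gives $\pi_{G,q,\beta}(u\conn v)\geq\P_{b(G)}(u\conn v)\geq1/2$.
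\end{proof}

\subsection{Expanders and random graphs}

For $S\subseteq V$, let $\partial S$ be the set of edges with exactly one endpoint in $S$. We call $G$ an \emph{$\alpha$-expander} if $|\partial S|\geq\alpha|S|$ for all connected $S$ with $|S|\leq n/2$. The next lemma is a standard exploration argument, in which the degrees play no role.

\begin{lemma}\label{lem:explore}
Let $0<\alpha\leq1$ and $b=\log(5/\alpha)$. In any graph, with $\P_b$-probability at least $3/4$, the open cluster $K$ of a given vertex satisfies $|\partial K|<\alpha|K|$.
\end{lemma}
\begin{proof}
Explore $K$ by repeatedly examining a new edge that leaves the set found so far. Extend the outcomes to an infinite i.i.d.\ sequence, and let $g_i$ be the number of closed outcomes between the $(i-1)$-th and the $i$-th open one. The $g_i$ are i.i.d.\ with mean $\emm^{-b}/(1-\emm^{-b})\leq\alpha/4$. If $|K|=t$, then the exploration sees $t-1$ open edges and all of $\partial K$, so $|\partial K|\leq g_1+\dots+g_t$. By the maximal inequality for i.i.d.\ averages, $\sup_t(g_1+\dots+g_t)/t\geq\alpha$ has probability at most $1/4$.
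\end{proof}

\begin{corollary}\label{cor:expander}
If $G$ is an $\alpha$-expander with $\alpha\leq1$, then $b(G)\leq\log(5/\alpha)$. Hence Theorems~\ref{thm:main} and~\ref{thm:glauber} apply for all $\beta\geq\log q+4\log(1/\alpha)+77$.
\end{corollary}
\begin{proof}
By Lemma~\ref{lem:explore}, with probability at least $1/2$ the clusters of $u$ and $v$ both have more than $n/2$ vertices, in which case they coincide.
\end{proof}

Galanis, Goldberg and Stewart~\cite{GGS} consider a uniformly random simple graph with degrees $x_1,\dots,x_n$, where $3\leq x_i\leq n^{1/50}$ and $\sum_ix_i^2\leq dn$. They prove that with high probability it is an $\alpha$-expander with $\alpha=\Omega(1/(d\log d))$. By Corollary~\ref{cor:expander}, for $\beta\geq\log q+O(\log d)$ these graphs admit a deterministic FPTAS, and the random-cluster dynamics mixes on them in $O_d(n\log n)$ steps.

The argument also covers graphs of low threshold rank. Suppose that the normalised Laplacian has at most $k$ eigenvalues below $\eta\in(0,1]$. By the easy direction of the higher-order Cheeger inequality~\cite{LOT}, there are no $k+1$ disjoint sets with $|\partial S|<\frac\eta2|S|$. Lemmas~\ref{lem:explore} and~\ref{lem:net} then give $b(G)=O(\log(2/\eta)\log(2k))$. So the near-linear sampler of Theorem~\ref{thm:glauber} applies to the graphs treated in~\cite{Narang}, at an inverse temperature that grows logarithmically in $k$.

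\subsection{Transitive graphs and graphs of bounded resistance}

\begin{corollary}\label{cor:transitive}
For every $\Delta\geq2$ there is a constant $C$ with the following property. For every integer $q\geq2$ and every $\beta\geq\frac2\Delta\log q+C$, there are an FPTAS for $Z_{G,q,\beta}$ and a polynomial-time sampler for $\mu_{G,q,\beta}$ on the class of all connected vertex-transitive simple graphs of degree~$\Delta$.

If moreover $G$ has diameter at most $n/\log n$ and $\beta\geq\log q+C$, then the random-cluster dynamics mixes in $O_\Delta(n\log n)$ steps.
\end{corollary}
\begin{proof}
By Mader's theorem~\cite{Mader}, $G$ is $\Delta$-edge-connected, so $s(G)\geq\Delta/2$.

Suppose first that the diameter is at most $n/\log n$. Hutchcroft and Tointon~\cite{HT} proved that there is $\eta=\eta(\Delta)>0$ such that, on every such graph, percolation with edge probability at least $1-\eta$ has a cluster of size at least $\eta n$ with probability at least $\eta$. By transitivity, each vertex lies in such a cluster with probability at least $\eta^2$. Taking the union of $\lceil\eta^{-2}\rceil$ samples raises this probability to $1/2$. Lemma~\ref{lem:net}, with $\calB$ the family of sets of size at least $\eta n$, gives $b(G)=O_\Delta(1)$. Theorems~\ref{thm:main} and~\ref{thm:glauber} now apply.

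Suppose next that the diameter $\ell$ exceeds $n/\log n$. We may assume that $n$ is large. Fix a vertex. Some sphere around it with radius in $[\ell/8,\ell/4]$ has size $\kappa=O(\log n)$. Let $A$ be the ball strictly inside this sphere. Then $|A|\geq\ell/8$. Also $|A|\leq n/2$, because $G$ contains two disjoint balls of this radius.

We use the following theorem of DeVos and Mohar~\cite{DM}. Let $G$ be vertex-transitive, and let $A$ be a connected set with $\kappa$ outside neighbours and $2\kappa^3+\kappa^2<|A|\leq n/2$. If the diameter is at least $31(\kappa+1)^2$, then $V$ splits into cyclically ordered classes of some size $a$, and each edge joins classes at cyclic distance at most $t$, where $at\leq\kappa/2$.

It follows that $G$ has treewidth $O(\log n)$. A tree decomposition of width $O(\log n)$ can be found in polynomial time~\cite{RS}, and dynamic programming then counts and samples exactly in time $q^{O(\log n)}\mathrm{poly}(n)$.
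\end{proof}

\begin{corollary}\label{cor:resistance}
For every $R$ there is a $b$ such that $b(G)\leq b$ whenever all effective resistances between vertices of $G$ are at most $R$.
\end{corollary}
\begin{proof}
Take one copy of each such finite graph, and identify one vertex of each copy with its own vertex of the infinite binary tree. In the resulting locally finite graph, the effective resistance from a vertex to infinity is uniformly bounded. Easo, Severo and Tassion~\cite{EST} proved that on such a graph there are $b_0<\infty$ and $\theta>0$ with $\P_{b_0}(v\conn\infty)\geq\theta$ for all $v$. So in each copy every vertex reaches the identified vertex with probability at least $\theta$. By Harris's inequality, any two vertices of the copy are joined with probability at least $\theta^2$. We may take $b=\max\{1,b_0\lceil\theta^{-2}\rceil\}$.
\end{proof}

\section{Details of the algorithms for the block polymer model}\label{sec:details}

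We begin with the bound on the number of polymers.

\begin{proof}[Proof of Lemma~\ref{lem:count}]
Let $F$ be a polymer. Let $H_1,\dots,H_r$ be the components of $(V,E\setminus F)$, and let $T_i$ be the set of vertices of $H_i$ that are endpoints of edges of $F$. Each $T_i$ is non-empty, and $\sum_i|T_i|\leq2|F|$.

Fix $i$ and $u\in T_i$. Under $\P_b$, a vertex $v$ of $H_i$ is joined to $u$ with probability at least $1/2$. A path from $v$ to $u$ stays in $H_i$ until it first visits $T_i$. So, in percolation on $H_i$, the cluster of $v$ meets $T_i$ with probability at least $1/2$. Apply Lemma~\ref{lem:net} to $H_i$, with $\calB$ the family of sets that meet $T_i$ and with $k=|T_i|$. By Harris's inequality, all of $T_i$ lies in one open cluster of $H_i$ with probability at least
\[
8^{-4|T_i|}\cdot4^{-|T_i|}=2^{-14|T_i|}.
\]

Let $\calE_F$ be the event that this happens for every $i$ and that all edges of $F$ are closed. These conditions concern disjoint sets of edges, so
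\[
\P_b(\calE_F)\geq\emm^{-b|F|}\,2^{-28|F|}=z^{|F|}.
\]
Suppose that $\calE_F$ occurs, and let $D$ be the set of closed edges. Each $T_i$ lies in a single vertex $K_i$ of $G_D$, and the $K_i$ are distinct. The edges of $F$ form a copy of $G_F$ on $K_1,\dots,K_r$. The closed edges of $H_i$ form a subgraph of $G_D$ that meets the rest of $G_D$ only at $K_i$. Hence $F$ is a piece of $D$. Only one piece of $D$ can contain $e$, so the events $\calE_F$ with $F\ni e$ are disjoint. The lemma follows.
\end{proof}

In the rest of the paper we set
\[
Q=q^{1/s(G)},\qquad L=2b+44,\qquad\delta=2\emm^{-4b-70}.
\]
We have $q^{\nu(D)}\leq Q^{|D|}$ for all $D$, and $L\leq46b\leq17\emm^b$. Under the hypotheses of Theorem~\ref{thm:main} we have $y\leq2\emm^{-\beta}$, so
\begin{equation}\label{eq:weights}
yQ\leq\delta,\qquad w(F)\leq\delta^{|F|},\qquad\text{and}\qquad\delta\emm^L=2\emm^{-2b-26}\leq\frac z{4L}.
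\end{equation}

\subsection{Polymer dynamics}

Both of our Markov chains are analysed by tracing a disagreement backwards in time, in the spirit of clans of ancestors~\cite{FFG} and information percolation~\cite{LS}. We cut time into \emph{windows} $I_j=[jL,(j+1)L]$ for $j\geq0$. Within a window, a disagreement will be able to spread only through one piece of a sparse random set of edges. Lemma~\ref{lem:count} controls such pieces, so we never need a pairwise notion of interaction.

\begin{lemma}\label{lem:coupling}
Let $b(G)\leq b$. Let $B_0,B_1,\dots$ be independent random subsets of $E$ such that
\begin{equation}\label{eq:sparse}
\Pr(W\subseteq B_j)\leq(4\emm^{-L})^{|W|}\qquad\text{for all $W\subseteq E$ and all $j$}.
\end{equation}
For $j\geq1$, let $D_j=B_{j-1}\cup B_j$. Let $X_t$ and $Y_t$ be subsets of $E$, defined on the same probability space, such that almost surely, for every $j\geq1$,
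\begin{enumerate}
\item[(a)] $X_t,Y_t\subseteq D_j$ for all $t\in I_j$, and
\item[(b)] if $X_t$ and $Y_t$ agree on a piece of $D_j$ at the start of $I_j$, then they agree on it at the end of~$I_j$.
\end{enumerate}
Then $\Pr(X_{(k+1)L}\neq Y_{(k+1)L})\leq m4^{-k}$ for every $k\geq1$.
\end{lemma}
\begin{proof}
Let $x=z/4$. Summing over the ways of splitting $W$ between $B_{j-1}$ and $B_j$ gives
\[
\Pr(W\subseteq D_j)\leq(8\emm^{-L})^{|W|}\leq x^{2|W|},
\]
where the last step uses $\emm^{-44}\leq2^{-63}$.

Suppose that the processes disagree at an edge $e_k$ at the end of $I_k$. By (a), $e_k$ lies in a piece $F_k$ of $D_k$. By (b), the processes disagree at some $e_{k-1}\in F_k$ at the end of $I_{k-1}$. Continuing in this way, we obtain edges $e_k,\dots,e_0$ and polymers $F_k,\dots,F_1$ with $e_j,e_{j-1}\in F_j$ and $F_j\subseteq D_j$.

Fix such a sequence. Either the even indices or the odd indices contribute at least half of $\sum_j|F_j|$, and the sets $D_j$ with $j$ of one parity are independent. So the probability that $F_j\subseteq D_j$ for all $j$ is at most $\prod_jx^{|F_j|}$. By Lemma~\ref{lem:count}, every edge $e$ satisfies
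\[
\sum_{F\ni e}|F|x^{|F|}\leq\max_{\ell\geq1}\ell4^{-\ell}=\tfrac14.
\]
We now sum over $e_0,F_1,e_1,\dots,F_k,e_k$, in this order, to obtain the bound $m4^{-k}$.
\end{proof}

The \emph{polymer dynamics} is a continuous-time version of the edge-based chain of~\cite{GGS}, applied to our polymers. Its state is a set $D\subseteq E$, and it is driven by independent Poisson clocks.
\begin{enumerate}
\item Each edge $e$ has a clock of rate $1$. When it rings and $e\in D$, the piece of $D$ that contains $e$ is removed from $D$.
\item Each polymer $F$ has a clock of rate $|F|w(F)$. When it rings, we say that $F$ is \emph{proposed}. If $F\cap D=\emptyset$ and $F$ is a piece of $D\cup F$, then $F$ is added to $D$.
\end{enumerate}
Suppose that $F$ is disjoint from $D$ and is a piece of $D\cup F$. Then Lemma~\ref{lem:pieces} gives $\pi_{G,q,\beta}(D\cup F)=w(F)\pi_{G,q,\beta}(D)$. The rates between these two states are $|F|w(F)$ and $|F|$. Hence the chain is reversible with respect to $\pi_{G,q,\beta}$.

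\begin{lemma}\label{lem:mixing}
Under the hypotheses of Theorem~\ref{thm:main}, the polymer dynamics at time $(k+1)L$ is within total variation distance $m4^{-k}$ of $\pi_{G,q,\beta}$, from any initial state.
\end{lemma}
\begin{proof}
Run the chain and a stationary copy with the same clocks. Let $B_j$ be the set of edges whose clock does not ring in $I_j$, together with all edges of the polymers proposed in $I_j$. These sets are independent. We check the hypotheses of Lemma~\ref{lem:coupling}.

Suppose that $e\notin D_j$. Then the clock of $e$ rings in $I_{j-1}$, after which $e$ is in neither state, and no polymer containing $e$ is proposed in $I_{j-1}\cup I_j$. This proves (a).

During $I_j$, both states and all proposed polymers are subsets of $D_j$. By Lemma~\ref{lem:pieces}, every polymer that is proposed or removed lies inside a single piece of $D_j$, and the outcome of the move depends only on the state within that piece. This proves (b).

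It remains to prove~\eqref{eq:sparse}. Let $A=\emm^L$. Let $N_1$ be the number of edges of $W$ whose clock does not ring in $I_j$, and let $N_2$ be the sum of $|F\cap W|$ over the proposals in $I_j$. Then $N_1$ and $N_2$ are independent, and $\E A^{N_1}=(1+(A-1)\emm^{-L})^{|W|}\leq2^{|W|}$. By~\eqref{eq:weights} and Lemma~\ref{lem:count},
\[
\log\E A^{N_2}=\sum_FL|F|w(F)\big(A^{|F\cap W|}-1\big)\leq\sum_{e\in W}\sum_{F\ni e}L|F|\Big(\frac z{4L}\Big)^{|F|}\leq\frac{|W|}4.
\]
If $W\subseteq B_j$ then $N_1+N_2\geq|W|$, so Markov's inequality gives~\eqref{eq:sparse}.
\end{proof}

\subsection{Listing polymers}

To run the dynamics we need the small polymers explicitly. We use an algorithm of Korhonen~\cite{Korhonen}, which lists the $N$ inclusion-minimal $u$--$v$ vertex separators of size at most $\ell$ in time $4^\ell(N+1)$ times a polynomial in the size of the graph. To list minimal $u$--$v$ edge cuts, we apply it to the line graph with two extra vertices, one joined to the edges at $u$ and the other joined to the edges at $v$.

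\begin{lemma}\label{lem:list}
If $b(G)\leq b$, then all polymers of size at most $\ell$ can be listed deterministically in time $2^{O(b\ell)}\mathrm{poly}(m)$.
\end{lemma}
\begin{proof}
Call the components of $(V,E\setminus F)$ the \emph{parts} of a polymer $F$. A polymer with one part is a single edge. The polymers with two parts are the minimal $u$--$v$ cuts of $G$, as $uv$ ranges over the non-loop edges.

Let $F'$ be a polymer with at least two parts. Let $u\neq v$ be endpoints of edges of $F'$ that lie in the same part $H$, and let $\Pi$ be a minimal $u$--$v$ cut of $H$. We call $F'\cup\Pi$ an \emph{extension} of $F'$. Its quotient is obtained from $G_{F'}$ by splitting one vertex into two adjacent vertices, each of which keeps at least one edge of $F'$. This creates no loop and no cut vertex, so every extension is a polymer.

Conversely, let $F$ be a polymer with at least three parts, so that $G_F$ is $2$-connected. Fix a vertex $a$ of $G_F$. It has a neighbour $a'$ that is not a cut vertex of $G_F-a$. (If $G_F-a$ has cut vertices, take a neighbour in the interior of an end-block.) Merge the parts $a$ and $a'$, and let $F'$ be the remaining edges of $F$. Since $G_F-\{a,a'\}$ is connected, $F'$ is a polymer. The edges between $a$ and $a'$ form a minimal cut of the merged part. Each of $a$ and $a'$ has a neighbour other than these two, so this cut separates two endpoints of edges of $F'$. Thus $F$ is an extension of $F'$.

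We therefore list the polymers of size at most $\ell$ with one or two parts, and then repeatedly list their extensions of size at most $\ell$, discarding duplicates. By Lemma~\ref{lem:count}, at most $z^{-\ell}$ polymers of size at most $\ell$ contain any given edge. So at most $mz^{-\ell}$ polymers are processed, each requires $O(\ell^2)$ calls to Korhonen's algorithm, and each call returns at most $z^{-\ell}$ cuts.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sampler}]
Let $k=\lceil\log(3m/\epsilon)\rceil$, $T=(k+1)L$ and $\ell=\lceil\log_2(3mT/\epsilon)\rceil$. List the polymers of size at most $\ell$. Simulate the polymer dynamics from $\emptyset$ for time $T$, using the clocks of the edges and of the listed polymers only.

By~\eqref{eq:weights} we have $2\delta\leq z/4$. So, by Lemma~\ref{lem:count}, the omitted clocks have total rate at most
\[
2^{-\ell}\sum_{e\in E}\sum_{F\ni e}|F|(2\delta)^{|F|}\leq m2^{-\ell}.
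\]
The probability that one of them would have rung is at most $\epsilon/3$. In the same way, all clocks together have rate at most $2m$. If more than $6mT/\epsilon$ rings occur, which has probability at most $\epsilon/3$, we stop and output $\emptyset$. By Lemma~\ref{lem:mixing}, the output is an $\epsilon$-sample. Each ring is handled by computing the blocks of a quotient graph, so the running time follows from Lemma~\ref{lem:list}.
\end{proof}

\subsection{Deterministic counting}

We prove zero-freeness by an induction of Kirkwood--Salsburg type. Deleting edges can increase $b(G)$, so the induction passes only through contractions. For $S\subseteq E$, let $G/S$ be the graph with edge set $E\setminus S$ obtained by contracting $S$. Then $b(G/S)\leq b(G)$, and $\nu$ takes the same values in $G/S$ as in $G$. We also use that $\nu$ is supermodular, that is, $\nu(D\cup S)-\nu(D)$ is non-decreasing in $D\subseteq E\setminus S$. This holds because the rank function of a graphic matroid is submodular. Define
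\[
\Xi_G^S(y)=\sum_{D\subseteq E\setminus S}y^{|D|}q^{\nu(D\cup S)}\qquad\text{and}\qquad
M_G(S)=\max_{W\subseteq E\setminus S}q^{\nu(S\cup W)}Q^{-|W|}.
\]
The quantity $M_G(S)$ is what lets the threshold depend on $q$ only through $Q$.

\begin{lemma}\label{lem:zerofree}
Let $q,Q\geq1$, and suppose that $b(G)\leq b$ and $q^{\nu(D)}\leq Q^{|D|}$ for all $D\subseteq E$. Let $y$ be complex with $|y|\leq z^2/(8Q)$. Then $\Xi_G(y)\neq0$, and for all $e\in E$ and $S\subseteq E$,
\[
|\Xi_{G/e}(y)|\leq2|\Xi_G(y)|\qquad\text{and}\qquad|\Xi_G^S(y)|\leq(4/z)^{|S|}M_G(S)\,|\Xi_G(y)|.
\]
\end{lemma}
\begin{proof}
The hypotheses are preserved by contraction. We use induction on $m$, the case $m=0$ being trivial. The bound for $S=\emptyset$ holds because $M_G(\emptyset)=1$, so fix a non-empty $S$. For subsets of $E\setminus S$, let
\[
\varphi(D)=q^{\nu(D\cup S)-\nu(D)}\qquad\text{and}\qquad a(R)=\sum_{R'\subseteq R}(-1)^{|R\setminus R'|}\varphi(R').
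\]
Then $\varphi(D)=\sum_{R\subseteq D}a(R)$, and therefore
\begin{equation}\label{eq:KS}
\Xi_G^S(y)=\sum_{R\subseteq E\setminus S}a(R)\,y^{|R|}\,\Xi_{G/S}^R(y).
\end{equation}

Call $R$ \emph{admissible} if every piece of $R\cup S$ meets $S$. Suppose that some piece misses $S$, and let $f$ be one of its edges. By Lemma~\ref{lem:pieces}, for $R'\subseteq R$ the value $\varphi(R')$ does not depend on whether $f\in R'$. So $a(R)=0$ unless $R$ is admissible. An admissible $R$ is determined by the pieces of $R\cup S$. Charging each piece to its first edge in $S$ and using Lemma~\ref{lem:count}, we get
\begin{equation}\label{eq:admissible}
\sum_{R\text{ admissible}}z^{|R|}\leq z^{-|S|}\prod_{e\in S}\Big(1+\sum_{F\ni e}z^{|F|}\Big)\leq(2/z)^{|S|}.
\end{equation}

By supermodularity, $\varphi$ is non-decreasing. This gives $|a(R)|\leq2^{|R|}\varphi(R)$. It also gives, with $W$ ranging over the subsets of $E\setminus(S\cup R)$,
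\[
\varphi(R)M_{G/S}(R)\leq\max_W\varphi(R\cup W)\,q^{\nu(R\cup W)}Q^{-|W|}
=\max_Wq^{\nu(S\cup R\cup W)}Q^{-|W|}\leq Q^{|R|}M_G(S).
\]
Now apply the induction hypothesis for $G/S$ to each term of~\eqref{eq:KS}. Since $8Q|y|/z\leq z$, the bound~\eqref{eq:admissible} yields
\begin{equation}\label{eq:step}
|\Xi_G^S(y)|\leq M_G(S)\,|\Xi_{G/S}(y)|\sum_{R\text{ admissible}}\Big(\frac{8Q|y|}z\Big)^{|R|}\leq(2/z)^{|S|}M_G(S)\,|\Xi_{G/S}(y)|.
\end{equation}

For an edge $e$ we have $\Xi_G=\Xi_{G/e}+y\,\Xi_G^{\{e\}}$ and $M_G(\{e\})\leq Q$. So~\eqref{eq:step} gives
\[
|\Xi_G(y)-\Xi_{G/e}(y)|\leq\frac{2Q|y|}z\,|\Xi_{G/e}(y)|\leq\tfrac12|\Xi_{G/e}(y)|.
\]
Hence $\Xi_G(y)\neq0$ and $|\Xi_{G/e}(y)|\leq2|\Xi_G(y)|$. Contracting the edges of $S$ one at a time gives $|\Xi_{G/S}(y)|\leq2^{|S|}|\Xi_G(y)|$. Substituting this into~\eqref{eq:step} completes the induction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:counter}]
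The zero-free disc, of radius $y_0=z^2/(8Q)$, is given by Lemma~\ref{lem:zerofree}. For the algorithm we use the interpolation method of Barvinok~\cite{Barvinok}, and we compute coefficients in the manner of Patel and Regts~\cite{PR}.

By~\eqref{eq:weights} we have $y\leq y_0/2$. The polynomial $\Xi_G$ has degree at most $m$, and $\Xi_G(0)=1$. Factorising it over its roots shows that the Taylor polynomial of $\log\Xi_G$ of degree $\ell$ has error at most $m2^{-\ell}$ at $y$. We take $\ell=\lceil\log_2(m/\epsilon)\rceil$.

It remains to compute this Taylor polynomial. For $W\subseteq E$ we have $\Xi_{G_W}(y)=\sum_{D\subseteq W}y^{|D|}q^{\nu(D)}$. Define the formal power series
\[
\psi(W)=\sum_{W'\subseteq W}(-1)^{|W\setminus W'|}\log\Xi_{G_{W'}}(y),\qquad\text{so that}\qquad\log\Xi_G=\sum_{W\subseteq E}\psi(W).
\]
If each edge is given its own variable in place of $y$, then $\psi(W)$ collects the monomials of $\log\Xi_G$ whose set of variables is exactly $W$. So $\psi(W)$ is divisible by $y^{|W|}$. Suppose that $W$ has a piece $F\neq W$. By Lemma~\ref{lem:pieces}, $\log\Xi_{G_{W'}}$ is the sum of a function of $W'\cap F$ and a function of $W'\setminus F$, and hence $\psi(W)=0$. So only polymers of size at most $\ell$ contribute. We list them by Lemma~\ref{lem:list}, and we compute each $\psi(W)$ up to degree $\ell$ in time $4^\ell\mathrm{poly}(m,\ell)$. The lemma now follows from~\eqref{eq:rc}.
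\end{proof}

\section{Details for the random-cluster dynamics}\label{sec:glauber}

\begin{proof}[Proof of Theorem~\ref{thm:glauber}]
We first run the chain in continuous time. Each edge is updated at rate $1$, and each update carries an independent uniform variable $U\in[0,1]$. An update of $e$ in state $D$ closes $e$ if
\[
U<\frac{y\,q^{c}}{1+y\,q^{c}},\qquad\text{where}\quad c=\nu(D\cup\{e\})-\nu(D\setminus\{e\})\in\{0,1\},
\]
and opens $e$ otherwise. The hypothesis on $\beta$ gives $qy\leq\delta$. So an update with $U\geq\delta$ opens its edge in every state.

Run the chain and a stationary copy with the same updates. Let $B_j$ be the set of edges that either receive no update in $I_j$ or receive an update in $I_j$ with $U<\delta$. These events are independent over edges and windows. By the last inequality of~\eqref{eq:weights}, each has probability at most $\emm^{-L}+L\delta\leq2\emm^{-L}$. So~\eqref{eq:sparse} holds.

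An edge outside $D_j$ is opened in $I_{j-1}$ and stays open throughout $I_j$, which gives condition~(a) of Lemma~\ref{lem:coupling}. Now let $e$ lie in a piece $F$ of $D_j$. During $I_j$ we have $D\cup\{e\}\subseteq D_j$, so by Lemma~\ref{lem:pieces} the value of $c$ depends only on $D\cap F$. This gives condition~(b).

Let $k=\lceil\log(2m/\epsilon)\rceil$ and $T=(k+1)L$. By Lemma~\ref{lem:coupling}, the two copies agree at time $T$ with probability at least $1-\epsilon/2$, and once they agree they continue to do so. The successive updates form the discrete-time chain. The number of updates by time $T$ is Poisson with mean $mT$, so it exceeds $2mT$ with probability at most $\emm^{-mT/3}\leq\epsilon/2$. Hence the discrete-time copies agree after $\lceil2mT\rceil=O(bm\log(m/\epsilon))$ steps with probability at least $1-\epsilon$.
\end{proof}

\end{document}
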